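\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\begin{document}

\title{Parallel generation of random graphs with arbitrary degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that almost uniform generation and approximate counting of graphs with prescribed degrees are in RNC. The result holds for simple graphs, bipartite graphs and directed graphs, with no restriction on the degree sequence.
\end{abstract}

\maketitle

\section{Introduction}

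It is a basic problem of randomized computation to generate a uniformly random graph with given degrees. Jerrum and Sinclair \cite{JS2} reduced it, by a construction of Tutte \cite{Tut}, to their Markov chain on matchings \cite{JS1}. Their algorithm takes polynomial time for the $P$-stable sequences, those for which changing two degrees by one increases the number of graphs by at most a polynomial factor. Many sequences are not $P$-stable \cite{EGMMS}. For bipartite and directed graphs the restriction was removed by Jerrum, Sinclair and Vigoda \cite{JSV}; see also \cite{BBV}. For simple graphs it was removed only recently, by the approximation scheme for perfect matchings in general graphs \cite{OA1, LM}. The conjecture of Kannan, Tetali and Vempala \cite{KTV}, that the switch chain mixes rapidly for all degrees, was also recently proved for bipartite graphs \cite{FQW} and for simple graphs \cite{OA2}.

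All these algorithms take polynomially many consecutive steps. It is natural to ask whether the problem is in RNC, that is, whether polynomially many processors can solve it in polylogarithmic time. One graph with given degrees can be constructed in this time \cite{AM}, and so can one perfect matching \cite{MVV}, but much less is known about random ones. Teng \cite{Teng} found a complexity obstruction to simulating the Markov chain on matchings in parallel. There are RNC samplers for several distributions whose partition functions are determinants \cite{AHSS, AHLVXY}, but they need exact counts, which are not available here. Parallel generators of graphs with given degrees have been developed for practical use \cite{BKM, CHMPTW}, without a guarantee of uniformity after polylogarithmic time.

Even the sampling of matchings which need not be perfect presents a difficulty. Consider a graph with $n$ vertices, $m$ edges and maximum degree $\Delta$, and a fixed edge activity. Up to logarithms, the parallel time is $\Delta^4$ in \cite{HKLYZ}, and Miao and Yin \cite{MY} improved it to $\min\{\Delta, m^{1/3}, n^{1/2}\}$. Tutte's construction requires both unbounded degrees and unbounded activities.

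In this paper we show that graphs with arbitrary degrees can be generated almost uniformly, and counted approximately, in RNC (the precise statement is Theorem \ref{thm:main}). To our knowledge no such algorithm was known for any of the three kinds of graphs.

The main obstacle is the failure of $P$-stability. We show that it can always be repaired by suitable weights on the vertices, which we call a potential. These weights may be exponentially large, and they have to be found within a polynomial factor. They play the role of the hole weights of \cite{JSV}, which are learned there along a sequential annealing schedule. We find them instead by divide and conquer. A matrix problem with given row and column sums is cut into two problems of the same kind, and we prove that potentials of the two pieces glue to a potential of the whole. We call this the gluing principle for potentials. The accuracy lost in one gluing is restored by sampling, so logarithmically many rounds suffice.

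To sample with a given potential we exchange alternating paths and cycles between independent matchings. Such crossovers were studied by Rabinovich, Sinclair and Wigderson \cite{RSW}, and the analysis of quadratic dynamics by relative entropy was developed by Caputo and Sinclair \cite{CS}. Cluster moves between replicas come from statistical physics \cite{SW, Hou}, and cycle exchanges between matchings are central in \cite{OA1}. The tool which we need, and prove, is that a crossover between two nearby activities contracts relative entropy by an absolute constant. We have not optimized the number of processors, which is a polynomial of large degree. Our method does not give an RNC sampler for the perfect matchings of an arbitrary graph.

We fix notation and prove a switching lemma in \S 2. In \S 3 we state the crossover principle and derive a sampler for matchings from it. Potentials and their gluing are the subject of \S 4. In \S 5 we combine these results, first for matrices and then for simple graphs. The crossover principle (Theorem \ref{thm:cross}) is proved in \S 6.

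\section{Preliminaries}

This section collects our conventions and a form of the classical alternating path argument.

\subsection{Parallel algorithms and relative entropy}
We work on a PRAM with fair random bits. An algorithm is \emph{fast in $x$} if it runs in time $(\log x)^{O(1)}$ on $x^{O(1)}$ processors. Sorting, finding connected components, and iterated sums and products of rational numbers are fast in the length of the input. We allow coins with rational bias, since rounding the biases to $O(\log (x/\eps))$ digits changes the law of the output of a fast algorithm by at most $\eps$. Distances between laws are measured in total variation.

The relative entropy is $D(\nu\|\mu)=\sum_x\nu(x)\log(\nu(x)/\mu(x))$. It is additive on products, and it does not increase when one Markov kernel is applied to both laws. By Pinsker's inequality the distance from $\nu$ to $\mu$ is at most $\sqrt{D(\nu\|\mu)/2}$.

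\subsection{Degree problems}
Let $A=(V,E)$ be a simple graph. For $f\in\Z^V$, let $\Omega(f)$ be the set of all $X\subset E$ with degree vector $\deg X=f$, and put $N(f)=|\Omega(f)|$. We add the subscript $A$ when necessary. A \emph{degree problem} is a pair $(A,d)$ with $N(d)>0$.

We write $\one_v$ for the unit vectors of $\Z^V$ and $\|\cdot\|$ for the $\ell^1$ norm, and we put $f!=\prod_v f_v!$. The relation $\tau\sqsubseteq\xi$ means that $\tau_v$ lies between $0$ and $\xi_v$ for every $v$. Note that $N(d+\delta)=0$ when $\|\delta\|$ is odd.

The integer $n\ge2$ is an upper bound for the number of vertices of the degree problems under discussion. We write $x\lesssim y$ if $x\le n^Cy$ with an absolute constant $C$. This relation is unchanged if $n$ is replaced by a fixed power of $n$.

The \emph{Tutte graph} of $A$ has two \emph{ports} $(e,u)$, $(e,v)$ for each edge $e=uv$, and $n$ numbered \emph{slots} at each vertex $u$. The two ports of an edge are adjacent, and $(e,u)$ is adjacent to every slot at $u$. A matching which covers all ports \emph{represents} the set $X$ of edges whose ports are matched to slots. It covers $\deg_X u$ slots at $u$. If $X$ and the covered slots are prescribed, there are exactly $(\deg X)!$ such matchings.

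\subsection{Switchings}
A random map from a finite set $P$ to a finite set $Q$ is \emph{light} if
$$\sum_{p\in P}\Pr(p\mapsto q)\lesssim 1\qquad\text{for every } q\in Q.$$
If a light map exists, then $|P|\lesssim|Q|$. A light map whose values are graphs, or pairs of graphs, remains light if we change a bounded number of edges of the output by any rule.

\begin{lem}\label{lem:switch}
Let $\alpha\in\Z^V$ with $\|\alpha\|\le2$. There is a light map $(X,Y)\mapsto(X',Y')$ on pairs of subsets of $E$ with the following property. If $\xi=\deg X-\deg Y-\alpha$, then
$$\deg X'=\deg X-\alpha-\tau,\qquad \deg Y'=\deg Y+\alpha+\tau$$
for some $\tau\sqsubseteq\xi$ with $\|\tau\|\le\|\alpha\|$.
\end{lem}

\begin{proof}
Put $\beta_v=\operatorname{sign}(\alpha_v)\min(|\alpha_v|,|\xi_v|)$ if $\alpha_v\xi_v<0$, and $\beta_v=0$ otherwise. The vectors $\alpha'=\alpha-\beta$ and $\xi'=\xi+\beta$ have opposite signs in no coordinate, and their sum is $\deg X-\deg Y$.

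Represent $X$ and $Y$ by independent uniformly random matchings which use the first slots at every vertex. Their symmetric difference consists of cycles and paths. The ends of the paths are the slots covered by just one of the matchings, and there are $|\alpha'_v|+|\xi'_v|$ of them at $v$. Mark the first $|\alpha'_v|$ of these. Exchange the two matchings on every path with a marked end, and let $X'$, $Y'$ be the sets represented by the result. The degree transferred from $X$ to $Y$ is $\alpha'+\tau'$, where $\tau'\sqsubseteq\xi'$ comes from the unmarked ends and $\|\tau'\|\le\|\alpha'\|$. The vector $\tau=\tau'-\beta$ has the required properties.

To see that the map is light, fix $(X',Y')$. Fix also the at most four ends of the exchanged paths, and which matching covered each of them; there are $n^{O(1)}$ choices. These data determine $\deg X$, $\deg Y$ and the slots covered by the two new matchings. So there are at most $(\deg X')!\,(\deg Y')!$ possible new pairs of matchings. Each determines the old pair, by exchanging the same paths again. The old pair was chosen with probability $1/((\deg X)!\,(\deg Y)!)$, and the product of these two numbers is at most $n^4$.
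\end{proof}

\section{Crossover principle for matchings}

Here we define the crossover of two matchings, state its contraction property, and use it to sample matchings with polynomially large activities.

\subsection{The crossover}
Let $G$ be a finite graph with positive edge activities $w$. For a matching $M$ put $w(M)=\prod_{e\in M}w_e$, and for $s>0$ let
$$Z_s(G)=\sum_M s^{|M|}w(M),\qquad \mu_s(M)=\frac{s^{|M|}w(M)}{Z_s(G)}.$$
Fix $s,s'>0$. The \emph{crossover} of a pair $(X,Y)$ of matchings is the random pair $(X',Y')$ obtained as follows. Independently for each connected component $C$ of $X\triangle Y$, exchange $X\cap C$ and $Y\cap C$ with probability
$$\frac{q_C}{1+q_C},\qquad q_C=(s/s')^{|Y\cap C|-|X\cap C|}.$$
Equivalently, $(X',Y')$ is drawn from $\mu_s\otimes\mu_{s'}$ conditioned on the multiset sum $X'+Y'=X+Y$. In particular the crossover preserves $\mu_s\otimes\mu_{s'}$. If $X$ and $Y$ are independent with laws $\nu$ and $\nu'$, we denote the law of $X'$ by $\nu*\nu'$.

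\begin{thm}\label{thm:cross}
There are rational absolute constants $\eta>0$ and $\theta\in[\frac12,1)$ such that, for all $G$, $w$, $\nu$, $\nu'$ and all $s,s'$ with $1\le s/s'\le1+\eta$,
$$D(\nu*\nu'\|\mu_s)\le\theta\big(D(\nu\|\mu_s)+D(\nu'\|\mu_{s'})\big).$$
\end{thm}

We call this the crossover principle, and postpone its proof to \S\ref{sec:proof}.

\subsection{Sampling by repeated crossovers}

\begin{prop}\label{prop:match}
Let $(G,w)$ have rational activities and description length $\ell$, and let $W=2+\sum_ew_e$. There are algorithms, fast in $\ell W/\eps$, which sample within distance $\eps$ of $\mu_1$, and which compute $Z_1(G)$ within relative error $\eps$ with probability at least $1-\eps$.
\end{prop}

\begin{proof}
Put $s_j=(1+\eta)^{-j}$, and let $L=O(\log W)$ be the least integer with $s_LW\le\frac12$. Select the edges independently with probabilities $s_Lw_e/(1+s_Lw_e)$. The result is a matching with probability at least $\frac12$, and on this event its law is $\mu_{s_L}$. So $k$ parallel trials give a sample within distance $2^{-k}$ of $\mu_{s_L}$.

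Let $\nu_{L,t}=\mu_{s_L}$ for all $t\ge0$. For $0\le j<L$, let $\nu_{j,0}$ be the point mass at the empty matching, and define
$$\nu_{j,t+1}=\nu_{j,t}*\nu_{j+1,t},$$
using the parameters $(s_j,s_{j+1})$. The numbers $D_{j,t}=D(\nu_{j,t}\|\mu_{s_j})$ satisfy $D_{L,t}=0$ and $D_{j,0}\le\log Z_1(G)\le W$. By Theorem \ref{thm:cross},
$$D_{j,t+1}\le\theta(D_{j,t}+D_{j+1,t}).$$
Put $z=(1-\theta)/(2\theta)\le1$, so that $\theta(1+z)=(1+\theta)/2$. Induction on $t$ gives
$$D_{j,t}\le Wz^{j-L}\Big(\frac{1+\theta}2\Big)^t .$$
Hence $\nu_{0,t}$ is within distance $\eps/2$ of $\mu_1$ for some $t=O(\log(W/\eps))$. A sample of $\nu_{0,t}$ is produced by a binary tree of crossovers of depth $t$ with independent leaves. This tree has $(W/\eps)^{O(1)}$ nodes, and each crossover is a computation of connected components. Taking $k=t+\lceil\log_2(2/\eps)\rceil$ trials at each leaf with $j=L$ proves the first assertion.

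The second follows in the usual way. Let $G$ have $m$ vertices. Choose $u_0<\dots<u_R=1$ with $u_0\le\eps/(4W)$, $u_{i+1}/u_i\le1+1/m$ and $R=O(m\log(W/\eps))$. Then $1\le Z_{u_0}\le e^{\eps/4}$. The ratio $Z_{u_{i+1}}/Z_{u_i}$ is the mean under $\mu_{u_i}$ of $(u_{i+1}/u_i)^{|M|}\in[1,e]$. By Hoeffding's inequality, polynomially many samples determine all these ratios within $\eps/(4R)$ with probability at least $1-\eps$. All the samples can be drawn simultaneously.
\end{proof}

\section{Gluing of potentials}

We now introduce potentials, show that a potential is all that is needed for fast sampling, and prove that potentials can be glued.

\subsection{Potentials}
Let $(A,d)$ be a degree problem and $K\ge1$ an integer. We call $\phi\in\Z^V$ a \emph{potential with constant $K$} if
\begin{equation}\label{eq:pot}
N(d+\delta)\le K\,2^{\langle\phi,\delta\rangle}N(d)\qquad\text{whenever }\|\delta\|\le2 .
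\end{equation}
The case $\phi=0$, $K\lesssim1$ is a form of $P$-stability. Potentials of two problems, both with constant $K$, form a potential of the disjoint union with constant $K$. Indeed $N(d+\delta)=0$ unless $\delta$ has even norm on both parts.

\begin{lem}\label{lem:four}
If \eqref{eq:pot} holds and $\|\delta\|\le4$, then $N(d+\delta)\lesssim K^2\,2^{\langle\phi,\delta\rangle}N(d)$.
\end{lem}

\begin{proof}
We may assume $\|\delta\|=4$. Apply Lemma \ref{lem:switch} to $\Omega(d+\delta)\times\Omega(d)$ with some $\alpha\sqsubseteq\delta$ of norm $1$. Then $\gamma=\alpha+\tau\sqsubseteq\delta$, and $\|\gamma\|=2$ by parity. Therefore
$$N(d+\delta)N(d)\lesssim\sum_{\gamma\sqsubseteq\delta,\ \|\gamma\|=2}N(d+\delta-\gamma)N(d+\gamma),$$
and we apply \eqref{eq:pot} to both factors.
\end{proof}

\begin{prop}\label{prop:use}
Suppose we are given $(A,d)$, the number $K$, and a potential $\phi$ with constant $K$ and $\max|\phi_v|\lesssim1$. Each of the following can be done by an algorithm which is fast in $nK/\eps$, the last two with probability at least $1-\eps$:\\
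1). sample within distance $\eps$ of the uniform law on $\Omega(d)$;\\
2). compute $N(d)$ within relative error $\eps$;\\
3). compute, for all $j,k\in V$ and within additive error $\frac12$, the numbers
$$R_{jk}=2^{\phi_j-\phi_k}N(d-\one_j+\one_k)/N(d)\in[0,K].$$
\end{prop}

\begin{proof}
We may assume $E\ne\emptyset$. For $e=uv$ put $\phi(e)=\phi_u+\phi_v$. In the Tutte graph, give the edge between the ports of $e$ the weight $\min(1,2^{\phi(e)})$. Give the edges from one of these ports to the slots the weight $\min(1,2^{-\phi(e)})$, and those from the other port the weight $1$. All weights are at most $1$. A matching which represents $X$ has weight
$$w_0\,2^{-\langle\phi,\deg X\rangle},\qquad w_0=\prod_e\min(1,2^{\phi(e)}).$$
Let $T$ be the subgraph formed by the ports and the first $d_u$ slots at each $u$. It has $m\le2n^2$ vertices. Let $Z(S)$ be the total weight of the matchings of $T$ whose set of uncovered vertices is $S$. Then
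\begin{equation}\label{eq:Z0}
Z(\emptyset)=w_0\,d!\,2^{-\langle\phi,d\rangle}N(d).
\end{equation}

We claim that $Z(S)\le KZ(\emptyset)$ if $|S|=2$. To a matching $M$ counted in $Z(S)$ we attach a set $X\subset E$. An edge with no port in $S$ belongs to $X$ if its ports are matched to slots. An edge $e$ with a port in $S$ belongs to $X$ if $\phi(e)<0$. In the second case we have chosen a state of $e$ of weight $1$, so $M$ has weight at most $w_02^{-\langle\phi,\deg X\rangle}$. The vector $\delta=\deg X-d$ depends only on $S$. Each element of $S$ contributes at most $1$ to its norm, so $\|\delta\|\le2$. Each $X$ comes from at most $d!$ matchings $M$. The claim now follows from \eqref{eq:pot} and \eqref{eq:Z0}.

For $x\in S$, exchanging the alternating path which starts at $x$ gives the standard inequality
$$Z(S)Z(\emptyset)\le\sum_{y\in S\setminus\{x\}}Z(S\setminus\{x,y\})\,Z(\{x,y\}).$$
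By induction $Z(S)\le(mK)^{|S|/2}Z(\emptyset)$ for all $S$.

Let $a=4m^2K$. Multiply the weights of $T$ by $a^2$, and then add the slot number $d_u+1$ at every $u$, with the original weights on its edges. Call the resulting weighted graph $G$. A matching of $T$ with uncovered set $S$ extends to $G$ in at most $2^{|S|}$ ways, and the added edges have weight at most $1$. Hence
$$Z_1(G)\le\sum_Sa^{m-|S|}2^{|S|}Z(S)\le a^mZ(\emptyset)\Big(1+\frac{2\sqrt{mK}}a\Big)^m\le2a^mZ(\emptyset).$$
So a sample from $\mu_1$ on $G$ is a perfect matching of $T$ with probability
$$P=a^mZ(\emptyset)/Z_1(G)\ge\tfrac12,$$
and on this event it represents a uniform element of $\Omega(d)$. The description length and the total activity of $G$ are $(nK)^{O(1)}$, so Proposition \ref{prop:match} gives 1). Estimates of $P$ and $Z_1(G)$ give 2) by \eqref{eq:Z0}.

For 3), note that $R_{jj}=1$, and that $R_{jk}=0$ if $j\ne k$ and $d_j=0$. In the other cases, consider the vertex set of $T$ with the last slot at $j$ removed and the extra slot at $k$ added. Let $P_{jk}$ be the probability that a sample covers exactly this set. Such matchings represent the elements of $\Omega(d-\one_j+\one_k)$, and they have exactly one edge outside $T$. Thus
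$$\frac{P_{jk}}P=\frac{d_k+1}{a^2d_j}\,R_{jk}.$$
It suffices to know $P$ and the $P_{jk}$ within $(nK)^{-O(1)}$, and polynomially many simultaneous samples achieve this.
\end{proof}

\subsection{Tables}
A \emph{table} is a degree problem in which $A$ is a complete bipartite graph with a matching, possibly empty, removed. We call the vertices of one side rows and those of the other side columns $1,\dots,p$. A subset of $E$ is then a matrix of zeros and ones, which vanishes in the \emph{forbidden} cells. The other cells are \emph{allowed}. Each row and each column has at most one forbidden cell. We write $r_i$ and $c_j$ for the prescribed row and column sums.

If column $j$ has a forbidden cell, let $j^*$ be its row and put $c^*_j=r_{j^*}$. Otherwise put $c_j^*=-1$. The table is \emph{sorted} if the pairs $(c_j,c_j^*)$ are lexicographically nonincreasing. This is the order used in the Fulkerson--Chen criterion \cite{Chen}. For columns $j,k$ put
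$$g(j,k)=N(d-\one_j+\one_k)/N(d).$$
A \emph{column potential with constant $K\ge1$} is a sequence of integers $\phi_1\le\dots\le\phi_p$ such that
$$g(j,k)\le K\,2^{\phi_k-\phi_j}\qquad\text{for all } j,k.$$

\begin{rem}
Suppose that no cell is forbidden and that both the row sums and the column sums are $p,p-1,\dots,1$. The only solution is a staircase. For any chain $1=j_0<\dots<j_b=p$, we may move the last one in the row of sum $j_{i-1}$ to column $j_i$, for each $i$. Hence $g(1,p)\ge2^{p-2}$, and a column potential with a polynomial constant must vary by an amount of order at least $p$.
\end{rem}

\begin{lem}\label{lem:order}
In a sorted table:\\
1). $g(i,j)\,g(j,k)\lesssim g(i,k)$ for all columns $i,j,k$;\\
2). $g(j,l)\lesssim g(j,k)$ if $l<k$ and $j\ne l$. In particular $g(k,l)\lesssim1$ if $l<k$.
\end{lem}

\begin{proof}
1). We may assume $i\ne j\ne k$. Apply Lemma \ref{lem:switch} with $\alpha=-\one_i$ to $X\in\Omega(d-\one_i+\one_j)$ and $Y\in\Omega(d-\one_j+\one_k)$. Here $\xi=2\one_j-\one_k$. The row sums of $X$ do not change, so neither does its number of ones. This forces $\tau=\one_j$. Hence $X'\in\Omega(d)$ and $Y'\in\Omega(d-\one_i+\one_k)$.

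2). Let $X\in\Omega(d-\one_j+\one_l)$. It suffices to change a bounded number of cells so as to move one unit from column $l$ to column $k$. Column $l$ has more ones than column $k$. If some row has a one in column $l$ and an allowed zero in column $k$, we move that one.

Otherwise the row $k^*$ exists, and it is the only row with a one in column $l$ and a zero in column $k$. It follows that $c_l=c_k$ and that the two columns agree in all other rows. Since the table is sorted, $l^*$ exists and $r_{l^*}\ge r_{k^*}$. In the columns $l$ and $k$, row $l^*$ has no ones, while row $k^*$ has one. So in some third column $u$, row $l^*$ has a one and row $k^*$ has a zero. We replace the ones at $(k^*,l)$ and $(l^*,u)$ by ones at the allowed cells $(k^*,u)$ and $(l^*,k)$.
\end{proof}

The first $r_i$ allowed cells of row $i$ are its \emph{home} cells. A column $l$ is a \emph{boundary} of the row if its home cells lie in columns $\le l$ and its other allowed cells lie in columns $\ge l$. Every row has a boundary: take the column of its last home cell, or the first column if $r_i=0$.

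\begin{lem}\label{lem:extend}
Let $\phi$ be a column potential with constant $K$. Extend it by giving each row $i$ the value $-\phi_{l(i)}$, where $l(i)$ is any boundary of that row. The result is a potential with constant $\lesssim K$.
\end{lem}

\begin{proof}
Let $X\in\Omega(d+\delta)$ with $\|\delta\|\le2$. If row $i$ has too many ones, it has a one outside its home cells, in a column $k\ge l(i)$. Deleting it changes $\langle\phi,\delta\rangle$ by $\phi_{l(i)}-\phi_k\le0$. If row $i$ has too few ones, it has an empty home cell, in a column $j\le l(i)$. Filling it changes $\langle\phi,\delta\rangle$ by $\phi_j-\phi_{l(i)}\le0$. Neither step increases $\|\delta\|$. After at most two steps the row sums are correct. We are then in $\Omega(d-\one_j+\one_k)$ for some columns $j,k$, possibly equal, with $\phi_k-\phi_j$ at most the original value of $\langle\phi,\delta\rangle$. The union of these sets has size $\lesssim K2^{\langle\phi,\delta\rangle}N(d)$.
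\end{proof}

\subsection{Cutting a table}\label{subsec:cut}
Consider a sorted table and an integer $t$ with $1\le t<p$. We call the columns $\le t$ left and the others right. Let row $i$ have $a_i$ home cells on the left and $b_i=r_i-a_i$ on the right. The \emph{slack} at $t$ is
$$\sigma=\sum_ia_i-\sum_{j\le t}c_j .$$
Any matrix with the row sums $r_i$ has, in row $i$,
\begin{equation}\label{eq:x}
a_i-x_i\ \text{ ones on the left},\qquad b_i+x_i\ \text{ ones on the right},
\end{equation}
with $x_i\ge0$. If it lies in $\Omega(d)$, then $\sum x_i=\sigma$. In particular $\sigma\ge0$.

We define two pieces. Each contains a copy of every old row, with its old forbidden cell if that cell lies in the piece, and $\sigma$ new rows without forbidden cells.
\begin{itemize}
\item The \emph{left piece} has the left columns, with sums $c_j+\sigma$. Its old rows have sums $a_i$, and its new rows have sum $t-1$.
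\item The \emph{right piece} has the right columns, with sums $c_j$. Its old rows have sums $b_i$, and its new rows have sum $1$.
\end{itemize}

\begin{lem}\label{lem:cut}
Both pieces are sorted tables. The slack of a piece at any position inside it equals the slack of the original table at that position.
\end{lem}

\begin{proof}
Take $X\in\Omega(d)$. On the right, move $x_i$ ones of each row $i$ vertically into separate new rows. On the left, fill $x_i$ allowed zeros of each row $i$, and for each filled cell add a new row whose only zero is in the column of that cell. This gives solutions of both pieces.

If row $i$ has its forbidden cell on the left, then $a_i=\min(r_i,t-1)$. If it has it on the right, then $b_i=\max(r_i-t,0)$. These are nonnegative nondecreasing functions of $r_i$, so the pieces are sorted.

The home cells of the old rows are unchanged. For a position $t'<t$, the new rows add $\sigma t'$ to both terms of the slack. For $t'>t$, the new rows contribute $\sigma$ home cells, which replaces the contribution $\sigma$ of the left columns.
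\end{proof}

\subsection{The gluing principle for potentials}
Suppose both pieces have column potentials. Add constants to them so that the last value $\phi_t$ of the left one and the first value $\phi_{t+1}$ of the right one are zero. We call the resulting nondecreasing sequence $\phi_1,\dots,\phi_p$ their \emph{gluing}.

\begin{thm}\label{thm:glue}
The gluing of two column potentials with constant $K$ is a column potential of the original table with constant $\lesssim K^2$.
\end{thm}

\begin{proof}
Let $(B,f)$ be the disjoint union of the two pieces. Extend $\phi$ to the rows of $B$ by Lemma \ref{lem:extend}, using the boundary $t$ for the new left rows and $t+1$ for the new right rows. We obtain a potential of $(B,f)$ with constant $\lesssim K$. It is nonnegative on the old left rows, nonpositive on the old right rows, and zero on the new rows.

Fix columns $j,k$, and put $\alpha=\one_k-\one_j$. Regard $X\in\Omega(d+\alpha)$ as a subgraph of $B$, in which the new left rows are full and the new right rows are empty. Apply Lemma \ref{lem:switch} to $X$ and $Y\in\Omega_B(f)$. The vector $\xi$ vanishes on the columns. By \eqref{eq:x} it equals $-x_i$ and $x_i$ on the left and right copies of row $i$. It equals $1$ on the new left rows and $-1$ on the new right rows. Hence $\langle\phi,\tau\rangle\le0$ for all $\tau\sqsubseteq\xi$. Since $\deg Y'=f+\alpha+\tau$, Lemma \ref{lem:four} shows that $Y'$ lies in a fixed set of size
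$$\lesssim K^2\,2^{\phi_k-\phi_j}N_B(f).$$

We next repair $X'$, which has degree vector $f+\xi-\tau$. Let $\tau$ have norm $\tau_{\rm new}$ on the new rows and $\tau_{\rm old}$ on the old rows, so that $\tau_{\rm new}+\tau_{\rm old}\le2$. The new rows of $X'$ differ from those of $X$ in $\tau_{\rm new}$ cells. Restore these cells, discard the new rows, and join the two copies of each old row. The column sums become $c+\gamma$, where
\begin{equation}\label{eq:gamma}
\gamma\ge0\ \text{ on the left},\qquad\gamma\le0\ \text{ on the right},
\end{equation}
and $\|\gamma\|=\tau_{\rm new}$. Row $i$ has $a_i-y_i$ ones on the left and $b_i+z_i$ on the right, where $y_i,z_i\ge0$ and $\sum|y_i-z_i|\le\tau_{\rm old}$. If $z_i>y_i$, delete $z_i-y_i$ of its ones on the right. If $y_i>z_i$, fill $y_i-z_i$ of its allowed zeros on the left.

Now the row sums are correct, \eqref{eq:gamma} still holds, and $\|\gamma\|\le2$. The entries of $\gamma$ sum to zero, so $\gamma=0$ or $\gamma=\one_l-\one_{l'}$ with $l\le t<l'$. By 2) of Lemma \ref{lem:order}, the repaired matrix lies in a fixed set of size $\lesssim N(d)$.

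We have changed a bounded number of cells, so the whole map is light. Therefore
$$N(d+\alpha)\,N_B(f)\lesssim N(d)\cdot K^2\,2^{\phi_k-\phi_j}N_B(f),$$
and $N_B(f)>0$ by Lemma \ref{lem:cut}.
\end{proof}

\subsection{Normalization}
The constant is squared at each gluing. The next result brings it back to a fixed polynomial.

\begin{prop}\label{prop:norm}
Let $\phi$ be a column potential of a sorted table, with a given constant $K$ and $\max|\phi_k|\lesssim1$. An algorithm fast in $nK/\eps$ computes, with probability at least $1-\eps$, a column potential $\phi'$ with constant $\lesssim1$, independent of $K$, such that $|\phi'_k-\phi_k|\le\log_2K+2$ for all $k$.
\end{prop}

\begin{proof}
Put
$$\Gamma_k=\max_jg(j,k)2^{\phi_j}=2^{\phi_k}\max_jR_{jk},$$
where $j$ runs over the columns. Since $R_{kk}=1$, the last maximum lies in $[1,K]$. By Lemma \ref{lem:extend} and 3) of Proposition \ref{prop:use}, we can compute integers $\lambda_k$ with $|\lambda_k-\log_2\Gamma_k|\le2$. Let $\phi'_k=\max_{l\le k}\lambda_l$. The bound on $|\phi'_k-\phi_k|$ holds because $\phi$ is nondecreasing.

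For $l<k$ we have $\Gamma_l\lesssim\Gamma_k$. Indeed, the terms of $\Gamma_l$ with $j\ne l$ are bounded by 2) of Lemma \ref{lem:order}, and the term $j=l$ is $2^{\phi_l}\le2^{\phi_k}\le\Gamma_k$. It follows that $\Gamma_k\lesssim2^{\phi'_k}\lesssim\Gamma_k$. By 1) of the same lemma, $\Gamma_j\,g(j,k)\lesssim\Gamma_k$. Hence $g(j,k)\lesssim2^{\phi'_k-\phi'_j}$.
\end{proof}

\section{Parallel generation of graphs with given degrees}

In this section we compute a potential with a polynomial constant for every degree sequence, and deduce our main theorem.

\subsection{Bipartite and directed graphs}
Bipartite graphs with given degrees on given sides are the solutions of a table without forbidden cells. By a directed graph we mean one without loops or repeated arcs; opposite arcs are allowed. Directed graphs with given out-degrees and in-degrees are the solutions of a square table whose diagonal is forbidden.

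\begin{prop}\label{prop:table}
For a sorted table with at most $n$ vertices, an algorithm fast in $n/\eps$ computes, with probability at least $1-\eps$, a column potential with constant $\lesssim1$ and entries of size $O(n\log n)$.
\end{prop}

\begin{proof}
Cut the table at its middle column, cut both pieces at their middle columns, and continue until every piece has one column. This takes at most $\lceil\log_2n\rceil$ rounds. By Lemma \ref{lem:cut}, the slack at each cut is a slack of the original table, and so is at most $n^2$. Every piece therefore has at most $n+n^2\lceil\log_2n\rceil\le n^4$ vertices.

Let $K_0=n^{O(1)}$ be the constant supplied by Proposition \ref{prop:norm} for tables of this size. A piece with one column has the column potential $0$ with constant $1$. We now undo the cuts, treating all cuts of one round simultaneously. If two sibling pieces have column potentials with constant $K_0$, their gluing has constant $n^{O(1)}K_0^2=n^{O(1)}$ by Theorem \ref{thm:glue}. Proposition \ref{prop:norm} turns it into a column potential with constant $K_0$, by a computation which is fast in $n/\eps$.

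There are fewer than $n$ normalizations, and we allow each the failure probability $\eps/n$. The differences $\max\phi-\min\phi$ add under gluing, and each normalization changes the entries by $O(\log n)$. So all entries are $O(n\log n)$. If this bound is violated, which happens only after a failure, we stop.
\end{proof}

\subsection{Simple graphs}
Let $A$ be the complete graph on $\{1,\dots,n\}$, and let $d_1\ge\dots\ge d_n$ satisfy $N(d)>0$. We reduce this problem to a table by one further cut. Let $h$ be the largest index with $d_h\ge h-1$. If $h=n$, the only solution is the complete graph, so we assume $h<n$. Put $H=\{1,\dots,h\}$ and $L=\{h+1,\dots,n\}$. Then
\begin{equation}\label{eq:HL}
d_i\ge h-1\ge d_v\qquad(i\in H,\ v\in L).
\end{equation}
For a graph $X$, let $X_0$ be the set of its edges between $H$ and $L$. A \emph{defect} of $X$ is a missing edge inside $H$ or an edge inside $L$. Let $x_u$ be the number of defects at $u$. Then
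\begin{equation}\label{eq:cross}
\deg_{X_0}i=\deg_Xi-h+1+x_i,\qquad\deg_{X_0}v=\deg_Xv-x_v
\end{equation}
for $i\in H$ and $v\in L$.

Define a table $(B,f)$ without forbidden cells as follows. Its columns are the $v\in L$, with sums $d_v$. Its rows are the $i\in H$, with sums $d_i-h+1$, together with
$$\sigma=\sum_{v\in L}d_v-\sum_{i\in H}(d_i-h+1)$$
new rows of sum $1$. If $X\in\Omega(d)$, then \eqref{eq:cross} gives $\sigma=\sum_ux_u$, so $0\le\sigma\le n^2$. We obtain a solution of the table from $X_0$ by moving $x_i$ ones of each row $i$ into new rows, and adding $x_v$ new rows with a one in column $v$. Thus $(B,f)$ is a sorted table.

\begin{prop}\label{prop:simple}
Let $\phi$ be a column potential of $(B,f)$ with constant $K$ and $\phi_{h+1}=0$. Extend it to the rows by Lemma \ref{lem:extend}, using the boundary $h+1$ for the new rows. Then its restriction to $H\cup L$ is a potential of $(A,d)$ with constant $\lesssim K^2$.
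\end{prop}

\begin{proof}
The extended potential is nonpositive on $H$, nonnegative on $L$ and zero on the new rows. Let $\alpha\in\Z^{H\cup L}$ have norm at most $2$. For $X\in\Omega(d+\alpha)$ and $Y\in\Omega_B(f)$, apply Lemma \ref{lem:switch} to $(X_0,Y)$, leaving $X$ unchanged inside $H$ and inside $L$. By \eqref{eq:cross}, the vector $\xi$ equals $x_i$ on $H$, $-x_v$ on $L$ and $-1$ on the new rows. Hence $\langle\phi,\tau\rangle\le0$. By Lemma \ref{lem:four}, $Y'$ lies in a fixed set of size $\lesssim K^22^{\langle\phi,\alpha\rangle}N_B(f)$. It remains to turn the other output into an element of $\Omega(d)$ by changing a bounded number of edges.

This output has the degrees $d_u-\tau_u$ on $H\cup L$, and it has an edge at each new row on which $\tau$ is nonzero. Delete those edges. For each $u\in H\cup L$ choose $|\tau_u|\le x_u$ defects at $u$. Remove all chosen defects, by adding the edge if it is inside $H$ and deleting it if it is inside $L$. We obtain a graph with degrees $d+\gamma$, where $\gamma\ge0$ on $H$, $\gamma\le0$ on $L$, and $\|\gamma\|\le\|\tau\|\le2$. If $\gamma\ne0$, there are three cases, in which $i,i'\in H$ and $v,v'\in L$.

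\emph{Case 1:} $\gamma=\one_i-\one_v$. By \eqref{eq:HL} the degree of $i$ exceeds that of $v$. So some $u\ne i,v$ is adjacent to $i$ and not to $v$. Replacing $ui$ by $uv$ gives an element of $\Omega(d)$.

\emph{Case 2:} $\gamma=\one_i+\one_{i'}$. The degree of $i$ is at least $h$, so $i$ has a neighbor in $L$. Deleting this edge leads to Case 1.

\emph{Case 3:} $\gamma=-\one_v-\one_{v'}$. The degree of $v$ is less than $h$, so some vertex of $H$ is not adjacent to $v$. Adding this edge leads to Case 1.

The whole map is light, and so $N(d+\alpha)\lesssim K^22^{\langle\phi,\alpha\rangle}N(d)$.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $d$ be the degree sequence of a simple graph, a bipartite graph or a directed graph on $n$ labelled vertices, and let $\Omega(d)$ be the set of all graphs of that kind with these degrees. Given $d$ and $0<\eps<\frac12$, a randomized parallel algorithm running in time $(\log(n/\eps))^{O(1)}$ on $(n/\eps)^{O(1)}$ processors produces\\
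1). a graph whose law is within total variation distance $\eps$ of the uniform law on $\Omega(d)$; and\\
2). a number which, with probability at least $1-\eps$, lies between $(1-\eps)|\Omega(d)|$ and $(1+\eps)|\Omega(d)|$.
\end{thm}

\begin{proof}
For bipartite and directed graphs, sort the columns and apply Proposition \ref{prop:table} and Lemma \ref{lem:extend}. For simple graphs, apply Proposition \ref{prop:table} to the table $(B,f)$, which has at most $n+n^2$ vertices, and then Proposition \ref{prop:simple}. In each case we obtain, with probability at least $1-\eps/2$, a potential whose constant and entries are bounded by a fixed power of $n$. We finish by Proposition \ref{prop:use} with accuracy $\eps/2$.
\end{proof}

\begin{rem}
The proof shows that every degree sequence has a potential with constant $n^{O(1)}$. In other words, every degree sequence becomes $P$-stable once a graph $X$ is given the weight $2^{-\langle\phi,\deg X\rangle}$, which is constant on $\Omega(d)$. Proposition \ref{prop:use} applies to every graph $A$, while the construction of $\phi$ uses the ordering of the vertices by degree. It would be interesting to know for which other graphs $A$ potentials exist and can be found in RNC.
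\end{rem}

\section{Proof of the crossover principle}\label{sec:proof}

We now prove Theorem \ref{thm:cross}. We will reveal the two matchings one edge at a time, and split the relative entropy of the pair between them. When $s=s'$ the two shares are equal by symmetry. In \S\ref{subsec:tree} we show that such a share is stable under a small change of measure. In \S\ref{subsec:general} we apply this to one alternating component at a time.

\subsection{Entropy on a tree}\label{subsec:tree}
Put $\psi(x)=x\log x-x+1\ge0$. In this subsection $C$ denotes absolute constants, and $\asymp$ means equality up to such constants. For $r>0$ and $\frac19\le\kappa\le9$ we have
\begin{align}
\psi(r\kappa)&\le C\big(\psi(r)+(\kappa-1)^2\big),\label{eq:psi1}\\
(\kappa-1)^2&\le C\big(\psi(r)+\psi(r\kappa)\big).\label{eq:psi2}
\end{align}
For $r\le10$ these follow from $\psi(x)\asymp(x-1)^2$ on $(0,90]$. For $r>10$ they follow from $\psi(r)\ge1$ and $\psi(r\kappa)\le C\psi(r)$.

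Consider a finite rooted tree, a positive probability law $\pi$ on its leaves, and a positive function $\rho$ on its leaves. Identify a node $u$ with the set of leaves below it, and put $\rho_u=\E_\pi(\rho\mid u)$. For a set $\cU$ of internal nodes define
$$\cD_\pi(\cU)=\sum_{u\in\cU}\ \sum_{v\text{ child of }u}\pi(v)\,\rho_u\,\psi(\rho_v/\rho_u).$$
The inner sum equals $\sum_v\pi(v)\rho_v\log(\rho_v/\rho_u)$. So if $\cU$ consists of all internal nodes, the sum telescopes to
\begin{equation}\label{eq:ent}
\Ent_\pi\rho=\E_\pi\Big(\rho\log\frac{\rho}{\E_\pi\rho}\Big)=\min_{c>0}\E_\pi\big(c\,\psi(\rho/c)\big).
\end{equation}

\begin{lem}\label{lem:tree}
There is an absolute constant $C_0\ge1$ with the following property. If $\pi'$ is a probability law on the leaves with $|\pi'/\pi-1|\le\eta\le\frac12$, then for every $\cU$,
$$\cD_{\pi'}(\cU)\le C_0\,\cD_\pi(\cU)+C_0\,\eta^2\Ent_\pi\rho .$$
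\end{lem}

On the left side the function $\rho$ on the leaves is the same, but its conditional means are taken under $\pi'$. The constant does not depend on the depth of the tree.

\begin{proof}
Write $\pi'=(1+\eta f)\pi$ with $|f|\le1$ and $\E_\pi f=0$. For $|z|\le\frac12$ let $\pi^z=(1+zf)\pi$. Put
$$p_u=\frac{\E_\pi(f\rho\mid u)}{\rho_u},\qquad q_u=\E_\pi(f\mid u),\qquad h^z_u=\frac{p_u-q_u}{1+zq_u}.$$
Both $p_u$ and $q_u$ lie in $[-1,1]$, and
$$\E_{\pi^z}(\rho\mid u)=\rho_uk^z_u,\qquad k_u^z=\frac{1+zp_u}{1+zq_u}=1+zh_u^z\in[\tfrac13,3].$$
Therefore, with $v$ running over the children of $u$,
\begin{equation}\label{eq:compare}
\cD_{\pi^z}(\cU)\asymp\sum_{u\in\cU}\sum_v\pi(v)\rho_u\,\psi\Big(\frac{\rho_v}{\rho_u}\cdot\frac{k^z_v}{k^z_u}\Big),
\qquad\Big|\frac{k_v^z}{k_u^z}-1\Big|\asymp|z|\,|h_v^z-h_u^z|.
\end{equation}
Let
$$S^z=\sum_u\sum_v\pi(v)\rho_u(h_v^z-h_u^z)^2,$$
where $u$ runs over all internal nodes. By \eqref{eq:psi1} and \eqref{eq:compare},
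\begin{equation}\label{eq:first}
\cD_{\pi'}(\cU)\le C\,\cD_\pi(\cU)+C\eta^2S^\eta .
\end{equation}
It remains to prove $S^\eta\le C\Ent_\pi\rho$.

First let $z=\pm\frac12$. The last expression in \eqref{eq:ent} shows that $\Ent_{\pi^z}\rho\le\frac32\Ent_\pi\rho$. By \eqref{eq:psi2} and \eqref{eq:compare}, applied to all internal nodes,
\begin{equation}\label{eq:half}
S^{\pm1/2}\le C\big(\Ent_\pi\rho+\Ent_{\pi^{\pm1/2}}\rho\big)\le C\Ent_\pi\rho .
\end{equation}

Next put $\beta=\frac12+\eta\le1$. Since $1+\eta q=\beta(1+q/2)+(1-\beta)(1-q/2)$, we have
$$h_u^\eta=F(h_u^{1/2},h_u^{-1/2}),\qquad F(x,y)=\frac{xy}{\beta y+(1-\beta)x},\quad F(0,0)=0.$$
The arguments of $F$ lie in $\Lambda\cup(-\Lambda)$, where $\Lambda$ is the convex cone $0\le x/3\le y\le3x$. On each of the two cones the partial derivatives of $F$ are at most $9$ in absolute value. For points in opposite cones we use $|F(x,y)|\le|x|+|y|$. In both cases
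$$|F(x,y)-F(x',y')|\le9\big(|x-x'|+|y-y'|\big).$$
Hence $S^\eta\le C(S^{1/2}+S^{-1/2})$. The lemma follows from \eqref{eq:first} and \eqref{eq:half}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cross}}\label{subsec:general}
We take $C_0$ to be an integer, choose a rational $\eta\in(0,\frac12]$ with $C_0\eta^2\le\frac12$, and put
$$\theta=\frac{C_0+\frac12}{C_0+1}.$$
By continuity we may assume that $\nu$ and $\nu'$ have full support. Let $\pi=\mu_s\otimes\mu_{s'}$, and let $\omega$ be the law of the pair produced by the crossover. From now on we denote this output pair by $(X,Y)$. The density $\rho=\omega/\pi$ is positive and depends only on the multiset $X+Y$. Since the crossover preserves $\pi$,
\begin{equation}\label{eq:dp}
\Ent_\pi\rho=D(\omega\|\pi)\le D(\nu\|\mu_s)+D(\nu'\|\mu_{s'}).
\end{equation}

We explore the pair in stages. To \emph{query} a matching at a vertex is to learn the partner of that vertex, or that it has none. A stage starts at the least unexplored vertex $a$, and a fair coin selects one of the two matchings. Query it at $a$, and go on querying the two matchings alternately at the last vertex reached. Stop when the walk returns to $a$ or a query finds no partner. In the latter case, make a second such walk from $a$, starting with the other matching. The stage thus reveals the component of $a$ in the multigraph $X+Y$, together with the matching to which each of its edges belongs.

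The possible histories form a finite tree, whose leaves determine $X$, $Y$ and the coins. We extend $\pi$ and $\omega$ to the leaves by means of the coins; their ratio is still $\rho$. Let $\cU_X$ and $\cU_Y$ be the sets of nodes at which $X$ and $Y$ are queried. The coin tosses contribute nonnegative terms to \eqref{eq:ent}, so
\begin{equation}\label{eq:sum}
\cD_\pi(\cU_X)+\cD_\pi(\cU_Y)\le\Ent_\pi\rho .
\end{equation}

We first show that
\begin{equation}\label{eq:marginal}
D(\nu*\nu'\|\mu_s)\le\cD_\pi(\cU_X).
\end{equation}
For a leaf, let $Q$ be the product of the ratios $\omega(v\mid u)/\pi(v\mid u)=\rho_v/\rho_u$ over the steps $u\to v$ on the way to it with $u\in\cU_X$. Then $\cD_\pi(\cU_X)=\E_\omega\log Q$. Under $\pi$ the matching $X$ is independent of $Y$ and the coins. So its law given a history is $\mu_s$ conditioned on the answers about $X$ in that history. At a leaf these answers determine $X$. Hence the product of $\pi(v\mid u)$ over the steps with $u\in\cU_X$ is $\mu_s(X)$, and at each leaf
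$$\frac{\omega}{Q}=\mu_s(X)\prod_{u\to v,\ u\notin\cU_X}\omega(v\mid u).$$
For a fixed value of $X$, at most one child of each node in $\cU_X$ is consistent with it. So the last product has sum at most $1$ over the leaves with this value of $X$. It follows that
$$\E_\omega\,\frac{(\nu*\nu')(X)}{\mu_s(X)\,Q}\le1,$$
and Jensen's inequality gives \eqref{eq:marginal}.

We next compare the two terms in \eqref{eq:sum}. Fix a node $o$ at which a stage starts, and let $G_o$ be the graph induced on the unexplored vertices. Let $\cT_o$ be the subtree which starts at $o$ and stops at the end of this stage. Suppose a leaf $b$ of $\cT_o$ reveals a component with vertex set $S$, on which the two matchings are $M$ and $M'$. Then
$$\pi(b\mid o)=\frac12\,s^{|M|}(s')^{|M'|}\,w(M)\,w(M')\,
\frac{Z_s(G_o-S)\,Z_{s'}(G_o-S)}{Z_s(G_o)\,Z_{s'}(G_o)} .$$
Interchanging the names of the two matchings within this stage, including the outcome of the coin, is an involutive automorphism $\iota$ of $\cT_o$. It exchanges the queries to $X$ with the queries to $Y$. The sizes $|M|$ and $|M'|$ differ by at most $1$, so
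$$\Big|\frac{\pi(\iota b\mid o)}{\pi(b\mid o)}-1\Big|\le\eta .$$
Moreover $\rho_{\iota b}=\rho_b$. Indeed $\rho$ depends only on $X+Y$, and the unexplored parts of the matchings have the same conditional law under $\pi$ at $b$ and at $\iota b$.

Apply Lemma \ref{lem:tree} on $\cT_o$, with the function $b\mapsto\rho_b$, the law $\pi_o=\pi(\cdot\mid o)$, the second law $\pi_o\circ\iota$, and the set of queries to $Y$. By the symmetry $\iota$, the left side of the lemma is the value of $\cD_{\pi_o}$ on the queries to $X$. Multiply the inequality by $\pi(o)$ and sum over $o$. Every internal node of the whole tree is an internal node of exactly one $\cT_o$, so we obtain
$$\cD_\pi(\cU_X)\le C_0\,\cD_\pi(\cU_Y)+\tfrac12\Ent_\pi\rho .$$
With \eqref{eq:sum} this gives $\cD_\pi(\cU_X)\le\theta\Ent_\pi\rho$. The theorem now follows from \eqref{eq:dp} and \eqref{eq:marginal}. \qed

\end{document}
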